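# REACHING A GOOD BOUNDARY VERTEX IN PERCOLATION

Claude

*Autonomous unpublished manuscript*

Suppose that each boundary vertex of a finite graph is assigned an increasing event of probability at least $1-\varepsilon$, and call the vertex *good* when its event occurs. We show that if the open cluster of the origin meets the boundary, then it contains a good vertex with conditional probability tending to 1 as $\varepsilon\to0$, uniformly over graphs, edge probabilities and events. This proves a conjecture of Flammant [arXiv:2609.03492], who established it for planar graphs with the origin and boundary on the outer face. The result holds also for directed percolation and for random cluster measures with $q\ge1$.

**1. Introduction.** Let $G=(V,E)$ be a finite graph with weights $p_e\in[0,1]$ $(e\in E)$. By a *percolation measure* we mean a probability measure on $\{0,1\}^E$ of the form

$$\mathbf P(\omega)\propto q^{\kappa(\omega)}\prod_{e\in E}p_e^{\omega_e}(1-p_e)^{1-\omega_e},\qquad q\ge1.$$

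Here $e$ is *open* if $\omega_e=1$, and $\kappa(\omega)$ counts the components of the open subgraph. The case $q=1$ is Bernoulli percolation, and in that case we allow some or all of the edges to be directed. Percolation measures are positively associated; see, for example, [5].

Fix an origin $o\in V$ and a set $B\subseteq V$, the "boundary." Write $C$ for the set of vertices that can be reached from $o$ along open paths. Suppose that to each $b\in B$ there corresponds an increasing event $A_b$, and that

$$(1)\qquad \mathbf P(A_b)\ge1-\varepsilon\qquad\text{for all }b\in B.$$

The events may depend on any edges and need not be related to one another. We wish to compare

$$R=\{C\cap B\ne\varnothing\}\qquad\text{and}\qquad R^*=\{A_b\text{ occurs for some }b\in C\cap B\}.$$

Flammant [3] conjectured that, in Bernoulli percolation, $R^*$ is likely given $R$ whenever $\varepsilon$ is small. Our main result confirms this.

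THEOREM 1. *For every $\delta>0$ there is an $\varepsilon>0$, depending only on $\delta$, such that (1) implies $\mathbf P(R^*)\ge(1-\delta)\mathbf P(R)$ for any percolation measure. More precisely, under (1), for every integer $k\ge2$,*

$$\mathbf P(R^*)\ge\Bigl(1-\frac2k-k^{2k}\varepsilon\Bigr)\mathbf P(R).$$

We deduce this from the following bound, in which bars denote complements.

THEOREM 2. *Under (1), for every integer $k\ge2$ and every $t\in(0,1]$ with $t\ge\mathbf P(\overline R)$,*

$$\mathbf P(\overline{R^*})\le t^{1-2/k}+k^{2k}\varepsilon\log(1/t).$$

In particular, if $R$ also has probability at least $1-\varepsilon$, then $R^*$ fails with probability at most $\varepsilon^{1-o(1)}$. This cannot be improved to $O(\varepsilon)$; see Section 3.

Two special cases of Theorem 1 were known. Flammant [3] proved it, with $\delta=2\sqrt\varepsilon$, for Bernoulli percolation on a planar graph having $o$ and $B$ on its outer face. His argument uses a left-first exploration of the cluster.

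The second case is that in which $G$ is undirected and $A_b$ says that the cluster of $b$ belongs to a fixed increasing family, the same for all $b$. The basic example is $A_b=\{b\leftrightarrow v\}$ for a fixed vertex $v$. Here one may take $\delta=\varepsilon$, by an inequality conjectured by Kozma and Nitzan [9]. For the recent proofs of this inequality and its variants see [2, 10, 12] and the expositions [1, 4, 7], and for $q>1$ see [6]. This case rests on the fact that $o$ and $b$ have the same cluster once they are connected. It does not cover events that vary with $b$ or that depend on edges away from the cluster of $b$.

(The interest in such statements comes from [9], where it is shown that even the qualitative form of the basic example implies that critical percolation on $\mathbb Z^d$, $d\ge2$, has no infinite cluster. So Theorem 1 also gives a short new proof of the finite-graph ingredient of that result. The difficulty is the same in all versions. For each fixed $b$, the event $A_b$ remains likely given $\{b\in C\}$. But *finding* a vertex of $C\cap B$ reveals closed edges, and these may spoil the event attached to the vertex found.)

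Section 2 contains the proofs, and Section 3 gives two examples and some open questions.

**2. Proofs of Theorems 1 and 2.** We argue by induction, conditioning on an edge at the origin and controlling the effect by a conditional correlation inequality. (An induction of this kind is used for a different purpose in [8].) The inequality we need is due to van den Berg, Häggström and Kahn; see [13], Theorem 1.3, and Sections 2 and 3 of that paper for random cluster measures and directed edges. Let $K$ be the set of edges lying on open paths that start at $o$. For any percolation measure the following holds.

(BHK) *If $Z\subseteq V\setminus\{o\}$ and $\mathbf P(C\cap Z=\varnothing)>0$, then any two events that are determined by $K$ and increasing in $K$ are positively correlated given $\{C\cap Z=\varnothing\}$.*

(Weights equal to 0 or 1 are covered by continuity.) This inequality, together with an ordering of the boundary, also figures in the proofs of the Kozma–Nitzan inequality [4, 7].

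Call $e$ *undecided* if $0<p_e<1$. For such an $e$ and $i\in\{0,1\}$, the measure $\mathbf P_i=\mathbf P(\cdot\mid\omega_e=i)$ is the percolation measure obtained by changing $p_e$ to $i$. We write $\mathbf E_i$ for its expectation. Let $S$ be the set of vertices that can be reached from $o$ along edges of weight 1. An edge *leaves* $S$ if it can be traversed from a vertex of $S$ to a vertex outside $S$.

LEMMA 1. *Let $e$ be an undecided edge leaving $S$, and let $W=\exp(-\sum_{v\in C}\lambda_v)$, where $\lambda_v\in[0,\infty)$ for $v\in V$. Then for every $b\in V$,*

$$\frac{\mathbf E_1[\mathbf 1_{\{b\in C\}}W]}{\mathbf E_1W}\ge\frac{\mathbf E_0[\mathbf 1_{\{b\in C\}}W]}{\mathbf E_0W}.$$

PROOF. Attach a new leaf to each $v\in V$, and let $Z$ be the set of these leaves. Whatever the value of $q$, the new edges are independent of each other and of the old edges, and the law of the old edges is unchanged. Choose the weights so that the new edge at $v$ is open with probability $1-e^{-\lambda_v}$.

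Given that $o$ does not reach $Z$, the law of the old edges has density $W/\mathbf EW$ with respect to $\mathbf P$. Since $e$ leaves $S$, the event $\{\omega_e=1\}$ agrees almost surely with $\{e\in K\}$. By (BHK) it is positively correlated with $\{b\in C\}$ under this conditional law, which is the assertion. $\square$

Fix an integer $k\ge2$ and set

$$c=1-\frac1k,\qquad \Gamma(x,y)=\bigl(x^{-1/k}+y^{-1/k}\bigr)^{-k}\quad(x,y>0),$$

with $\Gamma(x,y)=0$ if $xy=0$. Clearly $\Gamma(x,y)\le\min\{x,y\}$. As a multiple of a power mean with negative exponent, $\Gamma$ is concave and homogeneous of degree 1 on $[0,\infty)^2$, whence

$$(2)\qquad \Gamma(x+x',y+y')\ge\Gamma(x,y)+\Gamma(x',y').$$

The reason for this choice of $\Gamma$ and $c$ is the next inequality, whose proof we give at the end of the section.

LEMMA 2. *Let $p\in(0,1)$, and let $\pi:[0,\ell]\to(0,p]$ be continuous, piecewise smooth and nonincreasing, with $\pi(0)=p$. Put $\Delta=-\pi'/(\pi(1-\pi))$. For a measurable $\psi:[0,\ell]\to[0,\infty)$, define*

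$$J=c\int_0^\ell\Gamma(\psi\pi/p,1)\,\Delta\,ds,\qquad D=c\int_0^\ell\Gamma(\psi,1)\,\pi\Delta\,ds.$$

*Then $pe^{-J}+1-p\le e^{-D}$.*

We next formulate the statement to be proved by induction. We may assume $B\neq\varnothing$. List its vertices in any order as $b_1,\dots,b_n$, fix $L>0$, and let $\ell=nL$. Divide $[0,\ell]$ into $n$ consecutive intervals of length $L$, and set $b(s)=b_j$ for $s$ in the $j$th interval. Define

$$X(s)=\mathbf 1_{\{b(s)\in C\}},\qquad N(s)=\int_0^sX(r)\,dr,$$

and

$$F(s)=\mathbf Ee^{-N(s)},\qquad h(s)=\frac{\mathbf E[X(s)e^{-N(s)}]}{F(s)},\qquad u(s)=\mathbf P\bigl(\overline{A_{b(s)}}\bigr).$$

The function $F$ is positive, continuous and piecewise smooth, $F(0)=1$, and $h=-F'/F$ at all but finitely many points. One may think of scanning the boundary in order, detecting vertices of $C$ at rate 1; then $h$ is the hazard rate of the first detection. Integrals without limits will be over $s\in[0,\ell]$.

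LEMMA 3. *For any percolation measure, any increasing events $A_b$ and any bounded measurable $\psi:[0,\ell]\to[0,\infty)$,*

$$(3)\qquad \mathbf P(\overline{R^*})\le\exp\Bigl(-c\int\Gamma(\psi,1)\,h\Bigr)+\int\psi hu.$$

Here $\psi h$ should be regarded as a mass spread over the boundary. When an edge is revealed we will redistribute this mass so that its mean is preserved and, at every point, it is at least as large when the edge is open as when it is closed. Mass that evolves in this way cannot favor vertices whose events fail. Lemma 2 ensures that enough of it survives.

PROOF OF LEMMA 3. Write $Y=c\int\Gamma(\psi,1)h$. We use induction on the number of undecided edges.

Suppose first that no undecided edge leaves $S$ (this includes the base case). Then $C=S$ almost surely, and $h(s)=\mathbf 1_{\{b(s)\in S\}}$. Let $a=\mathbf P(\overline{R^*})$. If $b(s)\in S$, then $A_{b(s)}$ almost surely implies $R^*$, so $u(s)\ge a$. Thus $\int\psi hu\ge a\int\psi h\ge aY$, and the right side of (3) is at least $a(e^{-Y}+Y)\ge a$.

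Now let $e$ be an undecided edge leaving $S$, and let $p=\mathbf P(\omega_e=1)\in(0,1)$. Define $F_i,h_i,u_i$ as above, with $\mathbf P_i$ in place of $\mathbf P$, and set

$$\pi=pF_1/F,\qquad \Delta=h_1-h_0.$$

For each $s$, the variable $e^{-N(s)}$ has the form of $W$ in Lemma 1. Therefore $\Delta\ge0$. Since $F=pF_1+(1-p)F_0$, we have

$$(4)\qquad h=\pi h_1+(1-\pi)h_0=h_0+\pi\Delta$$

and $\pi/(1-\pi)=pF_1/((1-p)F_0)$. Taking logarithmic derivatives in the last identity gives $\pi'=-\pi(1-\pi)\Delta$. As $\pi(0)=p$, the functions $\pi$ and $\Delta$ are as in Lemma 2.

Let $\psi_0=\psi$, and define $\psi_1$ by

$$\psi_1h_1=\psi h_0+\psi\,\frac\pi p\,\Delta,$$

with $\psi_1=0$ where $h_1=0$. (At such points $h_0=\Delta=0$, so the identity holds there too.) Since $\pi\le p$, we have $0\le\psi_1\le\psi$. Put $Y_i=c\int\Gamma(\psi_i,1)h_i$. Applying the inductive hypothesis to $\mathbf P_i$ and $\psi_i$, and averaging over $i$, we obtain

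$$(5)\qquad \mathbf P(\overline{R^*})\le pe^{-Y_1}+(1-p)e^{-Y_0}+\int\bigl[p\psi_1h_1u_1+(1-p)\psi_0h_0u_0\bigr].$$

We have $u=pu_1+(1-p)u_0$, and positive association gives $u_1\le u$. So, by (4), the integrand in (5) is

$$\psi h_0u+\psi\pi\Delta u_1\le\psi hu.$$

For the remaining terms, take $J$ and $D$ as in Lemma 2. By (4), $Y=Y_0+D$. By homogeneity and (2),

$$\Gamma(\psi_1,1)h_1=\Gamma\bigl(\psi h_0+(\psi\pi/p)\Delta,\ h_0+\Delta\bigr)\ge\Gamma(\psi,1)h_0+\Gamma(\psi\pi/p,1)\Delta,$$

so $Y_1\ge Y_0+J$. Lemma 2 now yields

$$pe^{-Y_1}+(1-p)e^{-Y_0}\le e^{-Y_0}\bigl(pe^{-J}+1-p\bigr)\le e^{-Y_0-D}=e^{-Y},$$

and (3) follows from (5). $\square$

PROOF OF THEOREM 2. The case $t=1$ is trivial, so by continuity we may assume $\mathbf P(\overline R)<t<1$. As $L\to\infty$,

$$F(\ell)=\mathbf Ee^{-L|C\cap B|}\to\mathbf P(\overline R).$$

We can therefore choose $L$ and $s_0\in[0,\ell]$ with $F(s_0)=t$, that is, with $\int_0^{s_0}h=\log(1/t)$. Apply Lemma 3 with $\psi=k^{2k}\mathbf 1_{[0,s_0]}$. By (1), the last term of (3) is at most $k^{2k}\varepsilon\log(1/t)$. The exponential term is at most $t^{1-2/k}$, because

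$$c\,\Gamma(k^{2k},1)=\Bigl(1-\frac1k\Bigr)\Bigl(1+\frac1{k^2}\Bigr)^{-k}\ge\Bigl(1-\frac1k\Bigr)^2\ge1-\frac2k.\qquad\square$$

PROOF OF THEOREM 1. Join a new vertex $o'$ to $o$ by an edge that is open with probability $r\in(0,1)$. As in the proof of Lemma 1, this edge is independent of the others and does not change their law. Taking $o'$ as the origin multiplies the probabilities of both $R$ and $R^*$ by $r$. So Theorem 2 gives

$$1-r\mathbf P(R^*)\le\bigl(1-r\mathbf P(R)\bigr)^{1-2/k}-k^{2k}\varepsilon\log\bigl(1-r\mathbf P(R)\bigr).$$

Subtracting 1, dividing by $r$ and letting $r\to0$ gives the stated inequality. For the first assertion take $k\ge\max\{2,4/\delta\}$ and $\varepsilon=\delta k^{-2k}/2$. $\square$

PROOF OF LEMMA 2. Set

$$f=\Gamma(\psi,1),\qquad w=1-(\pi/p)^{1/k},\qquad z=f^{1/k}w.$$

These functions take values in $[0,1)$, and $w$ is nondecreasing with $w(0)=0$. Where $\psi>0$ we have $\psi^{-1/k}=f^{-1/k}-1$, and so

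$$(\psi\pi/p)^{-1/k}+1=(\pi/p)^{-1/k}\bigl(f^{-1/k}-w\bigr)=(f\pi/p)^{-1/k}(1-z).$$

Writing $g(x)=(1-x)^{-k}$, we conclude that

$$(6)\qquad p\,\Gamma(\psi\pi/p,1)=f\pi\,g(z).$$

This holds also where $\psi=0$, since both sides then vanish.

For $x\in[0,1]$ let

$$\Lambda(x)=\log\frac{1-p(1-x)^k}{1-p}.$$

Then $\Lambda(0)=0$, and $\Lambda'(x)=pk(1-x)^{k-1}/(1-p(1-x)^k)$ is positive and decreasing on $[0,1)$. Moreover $\Lambda(w(s))=\log[(1-\pi(s))/(1-p)]$, whose derivative in $s$ is $\pi\Delta$. Let $\beta$ be the measure on $[0,\ell]$ with density

$$cf\pi\Delta=cf\,\Lambda'(w)\,w'.$$

Its total mass is $D$, and by (6), $pJ=\int g(z)\,d\beta$.

We claim that

$$(7)\qquad \beta(\{z\le x\})\le\Lambda(x)\qquad\text{for }0<x<1.$$

On $\{z\le x\}$ we have $f\le\min\{1,(x/w)^k\}$. Hence, substituting $y=w(s)$ and using the concavity of $\Lambda$ twice,

$$\begin{aligned}
\beta(\{z\le x\})&\le c\int_0^1\min\{1,(x/y)^k\}\,\Lambda'(y)\,dy\\
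&\le c\Bigl[\Lambda(x)+\frac{x\Lambda'(x)}{k-1}\Bigr]\le c\,\frac k{k-1}\,\Lambda(x)=\Lambda(x).
\end{aligned}$$

This proves (7).

Since $D\le c\Lambda(1)<\Lambda(1)$, there is an $x_0\in[0,1)$ with $\Lambda(x_0)=D$. By (7) and integration by parts,

$$\begin{aligned}
pJ&=D+\int_0^1g'(x)\,\beta(\{z>x\})\,dx\\
&\ge D+\int_0^{x_0}g'(x)\bigl(D-\Lambda(x)\bigr)\,dx=\int_0^{x_0}g(x)\Lambda'(x)\,dx.
\end{aligned}$$

Substituting $y=p(1-x)^k$ in the last integral, and writing $y_0=p(1-x_0)^k$, we find

$$J\ge\int_{y_0}^p\frac{dy}{y(1-y)}=\log\frac{p(1-y_0)}{(1-p)y_0}.$$

Consequently

$$pe^{-J}+1-p\le\frac{(1-p)y_0}{1-y_0}+1-p=\frac{1-p}{1-y_0}=e^{-\Lambda(x_0)}=e^{-D}.\qquad\square$$

**3. Questions for further investigation.**

**A.** Let $\delta(\varepsilon)$ be the supremum of $\mathbf P(\overline{R^*}\mid R)$ over all instances of (1) with $\mathbf P(R)>0$. In contrast with the Kozma–Nitzan case, $\delta(\varepsilon)$ is not $O(\varepsilon)$. Consider Bernoulli percolation with parameter $\lambda/n$ on a star with center $o$ and $n$ leaves. Let $B$ be the set of leaves, and let $A_b$ be the event that some edge other than $ob$ is open. Then $R^*$ occurs exactly when at least two edges are open. As $n\to\infty$,

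$$\mathbf P(\overline{A_b})\to e^{-\lambda},\qquad \mathbf P(\overline R)\to e^{-\lambda},\qquad \mathbf P(\overline{R^*})\to(1+\lambda)e^{-\lambda}.$$

This also justifies the remark following Theorem 2. Combining the example with Theorem 1, and optimizing over $k$, we have, as $\varepsilon\to0$,

$$(1-o(1))\,\varepsilon\log(1/\varepsilon)\le\delta(\varepsilon)\le O\Bigl(\frac{\log\log(1/\varepsilon)}{\log(1/\varepsilon)}\Bigr).$$

We do not know whether $\delta(\varepsilon)$ is bounded by a positive power of $\varepsilon$, as it is in Flammant's planar case.

**B.** Theorem 1 becomes false if the events $\{b\in C\}$ are replaced by arbitrary increasing events $R_b$, even for product measure. Take $5m$ fair bits, and let $b$ range over the sets of $2m$ positions. Let $R_b$ be the event that all bits in $b$ are 1, and $A_b$ the event that at least $m$ bits outside $b$ are 1. As $m\to\infty$, the probabilities of $\bigcup_bR_b$ and of each $A_b$ tend to 1. But $\bigcup_b(R_b\cap A_b)$ requires $3m$ ones, so its probability tends to 0.

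What the proof uses about connectivity is that, as long as $C$ is not determined, there is an edge satisfying the conclusion of Lemma 1. Is there a usable substitute in strongly correlated models, such as level sets of the Gaussian free field?

**C.** Unwinding the induction in Lemma 3 produces random weights $M_b\ge0$, namely the final values of $\int_{\{b(s)=b\}}\psi h$. They do not depend on the events $A_b$. Each $M_b$ vanishes unless $b\in C$, and is positively correlated with every increasing event.

For Bernoulli percolation on a tree, Lyons [11] showed that suitable *increasing* weights make the second moment bound for $\mathbf P(R)$ sharp up to a constant. Are there, for every finite graph, increasing functions $M_b\ge0$, vanishing off $\{b\in C\}$, whose sum $M$ satisfies $\mathbf EM=\mathbf P(R)$ and $\mathbf EM^2=O(\mathbf P(R))$, with an absolute constant?
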